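\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{problem}{Open Problem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\pay}{pay}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}

\title{Exactly Truthful Multi-Dimensional Revenue Maximization\\ from Samples at the Optimal Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study revenue maximization from samples for $n$ bidders whose valuations are Lipschitz in $m$ independent parameters. Gonczarowski and Weinberg obtained an \emph{approximately} Bayesian incentive compatible (BIC) auction with revenue within $\eps$ of optimal from $\tilde O(n^7m^7/\eps^6)$ samples, and asked whether polynomially many samples suffice for exact BIC. We show that they do. Our auction uses $\tilde O(n^3m^5/\eps^2)$ samples for an arbitrary set of outcomes, and $\tilde O(n^2m^4/\eps^2)$ samples for a downward-closed one. A lower bound of $\Omega(n^2m^2/\eps^2)$ shows that both bounds have the optimal exponent of $\eps$, and that the second also has the optimal exponent of $n$. For a single bidder we determine the sample complexity to be $\tilde\Theta(m^2/\eps^2)$.

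As in earlier reductions to exact BIC, our multi-bidder auction keeps some of its samples private. We prove that this is necessary, even for two additive bidders and two items.
\end{abstract}

\section{Introduction}

A seller who wishes to maximize her revenue from several goods rarely knows the distributions of the bidders' values. More plausibly, she has samples from them. For a single good, the number of samples that she needs is known up to logarithmic factors \citep{ghz}. For several goods, where optimal auctions have no known usable structure, \citet{gw} showed that polynomially many samples still suffice to come within $\eps$ of the optimal revenue, provided that values are independent.

Their theorem leaves two things to be desired. First, the auction is only approximately Bayesian incentive compatible (BIC). The known general ways of making it exactly BIC use exponentially many samples in the number of goods, and the main open problem of their paper asks whether this can be avoided. Second, with values normalized to $[0,1]$, their proof uses $\tilde O(n^7m^7/\eps^6)$ samples for $n$ bidders and $m$ goods. Even for one bidder, the best known dependence on $\eps$ is $1/\eps^4$ \citep{ghtz}, compared with $1/\eps^2$ for a single good. In this paper we obtain exact incentive compatibility and the rate $1/\eps^2$ together.

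\begin{theorem}[Main Result, informal version of Theorem~\ref{thm:main}]\label{thm:informal}
For $n$ bidders whose valuations are Lipschitz in $m$ independent parameters, and for any set of outcomes, there is an exactly BIC and ex-post individually rational auction that uses $\tilde O(n^3m^5/\eps^2)$ samples and whose expected revenue is within $\eps$ of optimal. For downward-closed outcome sets, $\tilde O(n^2m^4/\eps^2)$ samples suffice.
\end{theorem}

The downward-closed case includes the usual auctions with additive or unit-demand bidders. The sample bounds hold in the worst case, and incentive compatibility has no failure probability. As in the open problem of \citet{gw}, the samples are part of the auction's internal randomness. Like their theorem, ours is information-theoretic, and we make no claim about running time.

\subsection{Brief Overview of Techniques}

We let each bidder buy a \emph{surrogate} who bids on her behalf in a base auction. If every surrogate has exactly a prescribed distribution, then the seller knows exactly what each surrogate is worth to each bidder, and can sell surrogates truthfully. The difficulty is to achieve the prescribed distribution, over exponentially many surrogates, from few samples.

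We treat the prescribed distribution as an inventory and sell it in logarithmically many simulated rounds. Each round posts a menu and subtracts from the inventory an unbiased estimate of the resulting demand. The real bidder takes part in one random round. If the inventory never runs out, then unbiasedness makes her surrogate's distribution exactly right. By duality, managing the inventory is a single-buyer pricing problem with production costs.

Two further ideas give the rate $1/\eps^2$. The usual way to make a menu robust is to discount it once, which leads to a grid of width $\eps^2$. We instead compare discounts of all sizes. Near-optimality limits what each doubling of the discount can gain, and this makes every scale equally cheap to estimate. Then, to keep rare types from exhausting parts of the inventory, we perturb prices by noise that is correlated according to a metric defined by the dual costs.

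\subsection{Applications and Extensions}

We prove a lower bound of $\Omega(n^2m^2/\eps^2)$ samples (Theorem~\ref{thm:lower}). For one bidder we match it up to logarithmic factors, with an algorithm that outputs an ordinary menu (Theorem~\ref{thm:single}).

One may prefer to publish all samples and fix the auction afterwards, which is the model of the main theorem of \citet{gw}. There we obtain an $\eta$-BIC auction from $\tilde O(nm^3/\eta^2)$ samples, in place of their $\tilde O(nm^4/\eta^3)$ (Corollary~\ref{cor:public}). We also show that in this model no finite number of samples suffices for $\eta=0$ (Theorem~\ref{thm:impossible}).

\subsection{Related Work and Brief Discussion}

Two lines of work are closest to ours. The first concerns sample complexity. \citet{ghtz} sharpen the logarithmic factors of \citet{gw} and show that the step of learning a discretized product distribution cannot be improved in general. Whether the resulting bounds for auctions are tight was left open. \citet{bcd} extend learnability to graphical models, again with approximate BIC. They remark that approximation is unavoidable when the prior is not known exactly, and Theorem~\ref{thm:impossible} gives a formal statement of this kind. Its proof uses the observation, familiar from locally robust implementation \citep{jmm}, that BIC for several nearby priors forces an ex-post envelope condition.

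The second line concerns reductions to exact BIC. Surrogates and the related assignment problems were introduced for welfare by \citet{hkm} and \citet{bh}, and were adapted to revenue by \citet{dw} and \citet{rw}. \citet{dhkn} and \citet{covz} use entropy-regularized selection of surrogates, as we do. In the absence of symmetry, all of these reductions need exponentially many samples in $m$, or the distribution itself. In particular, for outcome sets that are not downward closed, \citet{covz} require the full distribution. The abstract of the thesis of \citet{mah} announces a polynomial bound for welfare, for additive bidders under a smoothness assumption. The lower bound of \citet{glt} concerns queries to an allocation algorithm, which we do not restrict.

We also borrow Nisan's idea of discounting prices \citep[see][]{bbhm}, the truthfulness of the exponential mechanism \citep{hk}, and the exponential shifts of \citet{mpx}. Our use of the minimax theorem in each round is in the spirit of \citet{bl}.

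For more than one bidder, our bounds do not determine the exponent of $m$. For general outcome sets they also leave a factor of $n$.

\begin{problem}
Do $\tilde O(n^2m^2/\eps^2)$ samples suffice in Theorem~\ref{thm:informal}?
\end{problem}

Section~\ref{sec:model} gives the model and Section~\ref{sec:results} the formal results. The main result is outlined in Section~\ref{sec:overview} and proved in Section~\ref{sec:proof}. Section~\ref{sec:tight} treats one bidder and the lower bound, and Section~\ref{sec:ext} treats public samples. Supporting lemmas are proved in Appendix~\ref{app}.

\section{Model and Preliminaries}\label{sec:model}

\paragraph{Bidders, Outcomes, and Values.}
We use the model of \citet{gw}. There are $n$ bidders and an arbitrary set $X$ of outcomes. Bidder $i$ has a type $v_i\in[0,H]^m$ drawn from $V_i=\bigotimes_jV_{i,j}$, independently across bidders. Her value $v_i(x)\in[0,mLH]$ for each outcome $x$ is a known function of her type that is $L$-Lipschitz in each coordinate. Utilities are quasilinear, and payments may be negative. We call $X$ \emph{downward closed} if for every outcome and bidder there is another outcome that is worth $0$ to all types of that bidder and leaves all values of the other bidders unchanged. In all proofs we rescale so that $L=H=1$.

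\paragraph{Truthfulness.}
An auction is $\eta$-BIC if no type gains more than $\eta$ in expectation by misreporting when the others are truthful. It is BIC (for one bidder, IC) if it is $0$-BIC. It is \emph{interim IR} if every truthful type has nonnegative expected utility, and \emph{ex-post IR} if a truthful bidder's realized utility is always nonnegative. We write $\OPT_\eta(V)$ for the supremum of the revenue of interim IR and $\eta$-BIC auctions designed with knowledge of $V=\bigotimes_iV_i$, and $\OPT=\OPT_0$.

An \emph{auction with $N$ samples} is a single procedure, not depending on $V$, that receives the bids and $N$ independent samples from each $V_{i,j}$. Its utilities and revenue are averaged over the samples as well.

\paragraph{Additional Notation.}
For a measure $\mu$ we write $\mu F=\int F\,d\mu$, and $|\mu|$ for its mass. For a kernel $K(v,s)$, the vector $\mu K$ has entries $\mu K(\cdot,s)$. Lebesgue measure on $[0,1]$ is $U$. Lipschitz constants on $[0,1]^m$ refer to the $\ell_1$ norm, and bounds on derivatives hold almost everywhere on each axis-parallel line. The notation $\tilde O$ hides logarithmic factors in the parameters. As is customary, we suppress questions of measurability.

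A \emph{table} for bidder $i$ is an array whose rows are independent draws from $V_i$. Its \emph{empirical product} is the product of the empirical distributions of its $m$ columns. For distributions on $[0,1]$ define the metric
\[
d(P,T)=\sup_{I\text{ an interval}}\bigl|\sqrt{P(I)}-\sqrt{T(I)}\bigr|.
\]
For product distributions, $d$ is the maximum of this quantity over the coordinates.

\paragraph{Existing Tools.}
Besides the inequalities of Hoeffding and McDiarmid, we use the relative Vapnik--Chervonenkis inequality \citep[Theorem~5.1]{bbl}. Applied to intervals, with a union bound over coordinates, it gives the following.

\begin{theorem}\label{thm:vc}
If $T$ is the empirical product of $N$ rows drawn from $V_i$, then with probability at least $1-\delta$ we have $d(T,V_i)=O\bigl(\sqrt{\log(2mN/\delta)/N}\bigr)$.
\end{theorem}

We use closeness in $d$ as follows. Let $P,T$ be distributions on $[0,1]$ with $d(P,T)\le\omega$, and let $\beta\in(0,1]$. Every interval satisfies $|T(I)-P(I)|\le2\omega\sqrt{P(I)}+\omega^2\le\beta P(I)+2\omega^2/\beta$. Let $F$ be Lipschitz and let $n_F(y)=|F^{-1}(y)|$. For almost every $y$, each of the sets $A=\{F>y\}$ and $A=\{F<y\}$ is empty, is all of $[0,1]$, or is a union of at most $n_F(y)$ intervals. Hence
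\begin{equation}\label{eq:level}
|T(A)-P(A)|\le\beta P(A)+2\omega^2n_F(y)/\beta .
\end{equation}
Banach's indicatrix formula says that $\int g(y)n_F(y)\,dy=\int g(F)|F'|\,dU$ for $g\ge0$. Integrating \eqref{eq:level} over $y$ therefore gives, for $F\ge0$,
\begin{equation}\label{eq:oneD}
TF\le(1+\beta)PF+\frac{2\omega^2}{\beta}\,U|F'|.
\end{equation}

\section{Main Results}\label{sec:results}

\begin{theorem}[Main Result]\label{thm:main}
For every $0<\eps\le nmLH$ there are $\eta_0=\tilde\Omega\bigl(\eps^2/(n^2m^2LH)\bigr)$ and an auction with $\tilde O(n^3m^5L^2H^2/\eps^2)$ samples that, for every product distribution $V$, is BIC and ex-post IR and has expected revenue at least $\OPT_{\eta_0}(V)-\eps$. If $X$ is downward closed, then $\tilde O(n^2m^4L^2H^2/\eps^2)$ samples suffice.
\end{theorem}

In particular, any $\eta$-BIC and IR auction can be replaced by an exactly BIC one, at a revenue loss of $\tilde O(nm\sqrt{LH\eta})$, using polynomially many samples. This answers Open Problem~1 of \citet{gw} affirmatively.

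\begin{theorem}[Single Bidder]\label{thm:single}
Let $n=1$ and $0<\eps\le\sqrt m\,LH$. There is a deterministic algorithm that, given $\tilde O\bigl(m^2L^2H^2\eps^{-2}\log(2/\delta)\bigr)$ samples, outputs an IC and IR auction whose revenue is at least $\OPT(V)-\eps$ with probability at least $1-\delta$.
\end{theorem}

\begin{theorem}[Lower Bound]\label{thm:lower}
There are constants $m_0,c>0$ such that for all $n\ge1$ and $m\ge m_0$ some downward-closed setting has the following property. For $0<\eps\le cn\sqrt m\,LH$, any auction with $N$ samples that for every $V$ is BIC and interim IR and earns at least $\OPT(V)-\eps$ has $N=\Omega(n^2m^2L^2H^2/\eps^2)$. For $n=1$, the same bound holds for algorithms as in Theorem~\ref{thm:single} with $\delta=1/3$.
\end{theorem}

The last two results concern algorithms that output a fixed auction, which may be randomized but has no further access to samples.

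\begin{corollary}[Public Samples]\label{cor:public}
For every $0<\eps\le nmLH$ there is $\eta_0=\tilde\Omega\bigl(\eps^2/(n^2m^2LH)\bigr)$ such that for $0<\eta\le\eta_0$, from $\tilde O\bigl(nm^3L^2H^2\eta^{-2}\log(2/\delta)\bigr)$ samples one can output an auction that, with probability at least $1-\delta$, is $\eta$-BIC and ex-post IR and earns at least $\OPT_\eta(V)-\eps$.
\end{corollary}

\begin{theorem}[Private Samples Are Necessary]\label{thm:impossible}
Consider two additive bidders and two items, with values in $[0,1]$. There are no $N$ and $c>0$ for which some algorithm, for every $V$, outputs from $N$ samples with probability at least $c$ an auction that is BIC and interim IR for $V$ and earns at least $\OPT(V)-10^{-4}$.
\end{theorem}

\section{Main Result Proof Overview}\label{sec:overview}

\paragraph{Algorithm.} The auction has three steps.
\begin{enumerate}
\item From one training table per bidder, choose a base auction. It comes with a finite set $\cS$ of surrogates and a target distribution $B$ on $\cS$ for each bidder.
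\item For each bidder, draw tables with empirical products $T_1,\dots,T_J$. Before looking at $T_r$, choose a truthful menu of surrogates. If type $v$ buys surrogate $s$ from it with probability $K_r(v,s)$, subtract $\lambda_rT_rK_r$ from the inventory $B$, where $\lambda_r$ is a fixed weight.
\item With probability $\lambda_r$, offer the bidder the $r$th menu. Otherwise, give her a surrogate from the unsold inventory. Run the base auction on the surrogates.
\end{enumerate}

\paragraph{Exact Incentive Compatibility.}
Since coordinates are independent, $T_rK_r$ is an unbiased estimate of the true demand $V_iK_r$. An atypical table could overdraw the inventory, and simply discarding it would introduce bias. We therefore test each table on all rows but the last, and let the last row stand in for the bidder.

\paragraph{Revenue Close to Optimal.}
Give surrogate $s$ a production cost $y_s$, and let $W_y$ be, roughly, a constant minus the best profit under the training distribution. We maintain the inequalities $W_y\le\ip{y}{B_r}+a_r$ for all $y$, where $B_r$ is the rescaled remaining inventory and $a_r$ keeps account of revenue. Large costs then certify that the inventory is not overdrawn, and $y=0$ certifies the revenue. The main step is to show that one can sell a fifth of what remains while preserving all of these inequalities.

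\section{Proof of Main Result}\label{sec:proof}

\subsection{Parameters and the Base Auction}

Let $\Lambda=C_0\log\bigl(2nm(1+1/\eps)\bigr)$ for a large absolute constant $C_0$. Constants in $O(\cdot)$ do not depend on $C_0$. Put $\sigma=\eps/(n\Lambda^2)$ and $\gamma=\sigma/m$. We treat both cases of the theorem together, setting
\[
(\kappa,\Gamma)=(\gamma/n,\;m\Lambda)\ \text{ in the general case},\qquad
(\kappa,\Gamma)=(\gamma,\;\Lambda)\ \text{ in the downward-closed case},
\]
and
\[
t=\frac\sigma\Gamma,\quad \eta_0=\gamma t,\quad \tau=\frac{\kappa t}{100m\Lambda},\quad
\omega^2=\frac{\kappa t}{m^3\Lambda^4},\quad N=\Bigl\lceil\frac{\Lambda^2}{\omega^2}\Bigr\rceil,\quad J=\lceil5\Lambda\rceil .
\]
For large $C_0$, all of these lie between $e^{-\Lambda/10}$ and $e^{\Lambda/10}$. We use $J+1$ tables of $N$ rows per bidder. This is $\tilde O(m^3/(\kappa t))$ samples, as claimed in both cases. It suffices to bound the revenue loss by $O(n\sigma\Lambda)=O(\eps/\Lambda)$.

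We omit the bidder's index whenever possible. Let $P$ be the empirical product of her first table, the \emph{training table}. Call a product distribution $T$ \emph{close} if $d(T,P)\le\omega$. To account for types not seen in training, define the measures
\[
P_j^+=\Bigl(1+\frac1m\Bigr)P_j+\frac1mU,\qquad
R=\bigotimes_jP_j^++\frac1m\sum_j\Bigl(U_j\otimes\bigotimes_{l\ne j}P_l^+\Bigr),\qquad Q=P+\kappa R,
\]
where $U_j$ is $U$ on coordinate $j$. Note that $P\le R$ and $|R|\le2e^2$. Call a positive function $Z$ \emph{regular} if $\log Z$ is $(6/\tau)$-Lipschitz.

\begin{lemma}\label{lem:compare}
Let $T,T'$ be close and let $Z$ be regular. Then $TZ\le RZ$. If $F\ge0$ is Lipschitz and $|\partial_jF|\le Z$ for all $j$, then for all $\theta\in(0,1]$,
\[
TF\le(1+\theta)\,T'F+\frac{32m^2\omega^2}{\theta}\,RZ .
\]
\end{lemma}

Partition $[0,1]^m$ into $\lceil m/\eta_0\rceil^m$ congruent cubes, called \emph{cells}. Put $\zeta=1+2\kappa|R|$.

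\begin{lemma}\label{lem:base}
From the training tables one can choose, for each bidder, a close distribution $\hat V$, a finite set $\cS$, a distribution $B$ with full support on $\cS$, and prices $p\in[-2m,m]^{\cS}$, together with a randomized map from surrogate profiles to $X$, as follows. Let $w(v,s)$ be the expected value of type $v$ when her surrogate is $s$ and the other surrogates are drawn independently from their distributions $B$. Then:
\begin{enumerate}
\item If every $V_i$ is close, then $\sum_i\ip{p_i}{B_i}\ge\OPT_{\eta_0}(V)-O(n\sigma)$.
\item For all cells $s,s'\in\cS$ and all $v\in s$, we have $w(v,s)-p(s)\ge-\eta_0$ and $w(v,s)-p(s)\ge w(v,s')-p(s')-3\eta_0$.
\item In the general case, $\cS$ is the set of all cells and $\zeta B(s)=(\hat V+2\kappa R)(s)$. In the downward-closed case, $\cS$ consists of the cells of positive $\hat V$-mass, with $\zeta B(s)=\hat V(s)$, and a surrogate $\bot$ with $\zeta B(\bot)=2\kappa|R|$ and $w(\cdot,\bot)=p(\bot)=0$.
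\end{enumerate}
\end{lemma}

Each $w(\cdot,s)$ is $1$-Lipschitz with values in $[0,m]$, and $|\cS|\le e^{m\Lambda/4}$.

\subsection{From an Inventory Plan to an Exactly BIC Auction}\label{sec:auction}

A price vector $\pi\in\mathbb R^{\cS}$ is \emph{admissible} if $\max_s(w(v,s)-\pi_s)\ge0$ for every type $v$. Its \emph{logit menu} gives a bidder who reports $v$ the lottery and the expected payment
\[
K(v,s)\propto e^{(w(v,s)-\pi_s)/\tau},\qquad \pay(v)=\ip{K(v,\cdot)}{\pi}-\tau\Ent(K(v,\cdot)),
\]
where $\Ent$ is Shannon entropy. The lottery $K(v,\cdot)$ maximizes $\ip{z}{w(v,\cdot)-\pi}+\tau\Ent(z)$ over all lotteries $z$. So a logit menu is truthful, and it gives nonnegative utility if $\pi$ is admissible. The entropy term is at most $\tau\log|\cS|\le\sigma$. A \emph{mixed menu} is a distribution over admissible logit menus. For a mixed menu, $K$ and $\pay$ denote the averages, and both properties persist.

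\begin{lemma}[Inventory Plan]\label{lem:plan}
There are weights $\lambda_1,\dots,\lambda_J\ge0$ with sum at most $1$, and a rule that assigns to each sequence $T_1,\dots,T_{r-1}$ of close distributions a mixed menu $(K_r,\pay_r)$ with $|\pay_r|\le5m$, such that for all close $T_1,\dots,T_J$,
\[
\sum_r\lambda_rT_rK_r\le B\qquad\text{and}\qquad\sum_r\lambda_rT_r\pay_r\ge\ip pB-O(\sigma\Lambda).
\]
\end{lemma}

We prove Lemma~\ref{lem:plan} in Section~\ref{sec:plan}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix the training tables. For each bidder draw $J$ more tables, with empirical products $T_1,\dots,T_J$. Round $r$ is \emph{alive} if $T_1,\dots,T_{r-1}$ are close. Table $r$ \emph{passes} if the empirical product of its first $N-1$ rows is within distance $\omega/2$ of $P$. Define the measure
\[
T_r^*(A)=\Pr\bigl[\text{table $r$ passes and its last row is in }A\bigm|\text{the multiset of entries of each of its columns}\bigr].
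\]
Given these multisets, the columns are in independent uniformly random orders. So the seller can compute $T_r^*$, and $T_r^*\le T_r$. Deleting a row moves the empirical product by at most $N^{-1/2}\le\omega/4$. Hence $T_r^*=0$ if $T_r$ is not close, and $T_r^*=T_r$ if $d(T_r,P)\le\omega/4$. Any sequence of close distributions extends to one of length $J$, so Lemma~\ref{lem:plan} shows that for all tables
\[
B^{\mathrm{left}}=B-\sum_{r\text{ alive}}\lambda_rT_r^*K_r\ \ge\ 0 .
\]

Select round $r$ with probability $\lambda_r$, and no round with the remaining probability. \emph{Admit} the bidder if the selected round is alive and its table passes. If she is admitted and reports $v$, draw her surrogate from $K_r(v,\cdot)$. Otherwise, draw it from $B^{\mathrm{left}}/|B^{\mathrm{left}}|$ and charge her nothing. Let $x$ be the outcome assigned to the resulting surrogate profile. Put $\bar w=\sum_sK_r(v,s)w(v,s)$, so that $\pay_r(v)\le\bar w$. An admitted bidder pays $\pay_r(v)\cdot v(x)/\bar w$ if $\pay_r(v)>0$, and pays $\pay_r(v)$ otherwise. This is ex-post IR.

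\emph{Surrogates have distribution $B$.} The last row of table $r$ has distribution $V_i$. It is independent of the earlier tables and of whether table $r$ passes. So the probability that a truthful bidder is admitted and receives $s$ is
\[
\E\sum_{r\text{ alive}}\lambda_r(T_r^*K_r)(s)=B(s)-\E B^{\mathrm{left}}(s).
\]
Given all column multisets, she is not admitted with probability $1-\sum_{r\text{ alive}}\lambda_r|T_r^*|=|B^{\mathrm{left}}|$. So the probability that she is not admitted and receives $s$ is $\E B^{\mathrm{left}}(s)$. The total is $B(s)$.

\emph{Incentives.} The surrogates of the other bidders are thus independent and have exactly their distributions $B$. So surrogate $s$ is worth exactly $w(v,s)$ to type $v$, and an admitted report $v$ costs exactly $\pay_r(v)$ in expectation. An admitted bidder therefore faces a truthful menu. Her report affects neither her admission nor what happens if she is not admitted. Hence the auction is BIC.

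\emph{Revenue.} By the same argument, her expected payment is $\E\sum_{r\text{ alive}}\lambda_rT_r^*\pay_r$. Now let the training tables be random too. By Theorem~\ref{thm:vc}, with probability $1-O(n\Lambda e^{-\Lambda})$ all empirical products are within $\omega/8$ of the true distributions. In this event every $V_i$ is close, all rounds are alive, and $T_r^*=T_r$. By Lemmas~\ref{lem:base} and~\ref{lem:plan}, the sum over bidders of $\sum_r\lambda_rT_r^*\pay_r$ is then at least $\OPT_{\eta_0}(V)-O(n\sigma\Lambda)$. The complementary event costs $O(n^2m\Lambda e^{-\Lambda})=O(\sigma)$.
\end{proof}

\subsection{Constructing the Plan}\label{sec:plan}

Let $Y_s=m/(\gamma B(s))$. A \emph{cost vector} is any $y$ with $0\le y_s\le Y_s$ for all $s$. Given prices $\pi$, the \emph{loss} from selling $s$ and the buyer's \emph{regret} from buying it are
\[
\ell_s=3m-\pi_s+y_s,\qquad \rho(v,s)=\max_{s'}\bigl(w(v,s')-\pi_{s'}\bigr)-\bigl(w(v,s)-\pi_s\bigr).
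\]
A \emph{best response} is a map $o$ with $\rho(v,o(v))=0$ for all $v$. For a measure $\mu$ of mass at most $2$, let $W_y(\mu)$ be the infimum of $\mu\ell_o=\int\ell_{o(v)}\,d\mu(v)$ over admissible prices and their best responses. We write $W_y=W_y(Q)$. Chosen prices are at most $m$, so $W_y\ge0$.

Call an admissible $\pi$ \emph{standard} if $\pi\in[-3m,2m]^{\cS}$ and, in the downward-closed case, $\pi_\bot\le0$. The infimum may be restricted to standard prices. Indeed, if all chosen prices are negative, raise all prices equally until the largest chosen price is $0$. Some chosen price is now nonnegative, which forces all prices to be at least $-m$. Then lower prices above $2m$ to $2m$, and lower a positive price of $\bot$ to $0$. The old choices remain best responses.

For standard $\pi$ we have $\ell_s\ge m$. Moreover, every type has a surrogate $s$ with $w(v,s)\ge\pi_s$ and $\log(\ell_s/m)\le\Gamma$. In the general case this follows from $B(s)\ge\kappa m^{-m}/|\cS|$. In the downward-closed case take $s=\bot$ and use $B(\bot)\ge\kappa$. Consequently, for every $u>0$,
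\begin{equation}\label{eq:nudge}
\text{the prices }\ \pi_s+u\log(\ell_s/m)-u\Gamma\ \text{ are admissible.}
\end{equation}
Define the \emph{smoothed loss}
\[
G_u(v)=\min_s\ \ell_s\,e^{\rho(v,s)/u}.
\]
It is nonincreasing in $u$, it is at most $\ell_{o(v)}$, and $\log G_u$ is $(2/u)$-Lipschitz. A best response to the prices \eqref{eq:nudge} attains this minimum, so its loss at those prices is at most $G_u(v)+u\Gamma$. Therefore
\begin{equation}\label{eq:WG}
W_y(\mu)\le\mu G_u+2u\Gamma .
\end{equation}
Applying \eqref{eq:WG} at all scales $u=2^it$ gives the following lemma.

\begin{lemma}\label{lem:chain}
Let $T,T'$ be close and let $\mu\ge T'$ have mass at most $2$. For any cost vector $y$, standard $\pi$, and best response $o$,
\[
TG_t\le T'G_t+\bigl(\mu\ell_o-W_y(\mu)\bigr)+\frac\kappa4RG_t+O(\sigma\Lambda).
\]
\end{lemma}

Call a pair $(B',a)\in\mathbb R^{\cS}\times\mathbb R$ \emph{feasible} if $W_y\le\ip y{B'}+a$ for all cost vectors $y$.

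\begin{lemma}\label{lem:start}
There is a feasible pair $(B_1,a_1)$ with $B_1=e^{3\gamma}\zeta B$ and $a_1=3m-\ip pB+O(\sigma\Lambda)$.
\end{lemma}

The next lemma supplies the price noise. The noise is Lipschitz in a given metric, and it concentrates a logit choice on a set of small diameter in that metric.

\begin{lemma}\label{lem:noise}
Let $D$ be a pseudometric on a finite set $\cS$ with diameter at most $2$, and let $0<\alpha<1/4$. There is a random function $b:\cS\to\mathbb R$ that always satisfies $|b(s)-b(s')|\le D(s,s')/8$ and has the following property. For any fixed positive weights $(x_s)$, if $s$ and $s'$ are drawn independently given $b$ with probabilities proportional to $x_se^{b(s)/\alpha}$, then
\[
\E D(s,s')=O\bigl(\alpha\log^2(1/\alpha)\log(|\cS|/\alpha)\bigr).
\]
\end{lemma}

\begin{lemma}[One Round]\label{lem:round}
There is an absolute constant $C$ such that for every feasible $(B',a)$ there is a mixed menu $(K,\pay)$ with $|\pay|\le5m$ for which, for every close $T$, the following pair is feasible:
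\[
\Bigl(\frac{5B'-TK}{4},\ \frac{5a-T(3m-\pay)+C\sigma\Lambda}{4}\Bigr).
\]
\end{lemma}

\begin{proof}
We need a mixed menu such that for all close $T$ and all cost vectors $y$,
\begin{equation}\label{eq:game}
T(3m-\pay)+\ip y{TK}+4W_y\le5\bigl(\ip y{B'}+a\bigr)+C\sigma\Lambda .
\end{equation}
We use admissible prices in $[-4m,\,2m+t\log(6+\max_sY_s/m)]^{\cS}$. They form a compact set, on which the left side of \eqref{eq:game} is continuous. By the minimax theorem and compactness, it suffices to satisfy \eqref{eq:game} in expectation for an arbitrary finitely supported distribution of $(T,y)$. Fix one, and let $\bar y=\E y$. By feasibility at $\bar y$, it is enough to achieve
\begin{equation}\label{eq:goal}
\E\bigl[T(3m-\pay)+\ip y{TK}\bigr]+4\E W_y\le5W_{\bar y}+O(\sigma\Lambda).
\end{equation}

\emph{The menu.} Choose standard $\pi$ and a best response $o$ that attain $W_{\bar y}$ up to $\sigma$. Let $\ell^y$ and $G^y$ be the loss and the smoothed loss $G_t$ of $\pi$ under costs $y$. Put
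\[
\bar\ell=\E\ell^y,\qquad f(v)=\bar\ell_{o(v)},\qquad\bar G=\E G^y,\qquad\Delta=Qf-\E W_y .
\]
Then $\bar G\le f$, and by the choice of $\pi$ and by \eqref{eq:WG},
\begin{equation}\label{eq:budget}
Qf\le W_{\bar y}+\sigma,\qquad Q(f-\bar G)\le\Delta+2\sigma .
\end{equation}
The random variables $z_s=\ell_s^y/\bar\ell_s$ are positive and have mean $1$. Let $D(s,s')=\E|z_s-z_{s'}|$ and $\alpha=\tau/t$. Draw $b$ from Lemma~\ref{lem:noise}, independently of $(T,y)$, and use the logit menu with prices
\[
\pi'_s=\pi_s+t\log(\bar\ell_s/m)-t\Gamma-t\bigl(b(s)-\min b\bigr).
\]
These are admissible by \eqref{eq:nudge}, and they lie in our compact set. Writing $c_s(v)=\bar\ell_se^{\rho(v,s)/t}$, the choice probabilities are $K_s=K^b(v,s)\propto(c_se^{-b(s)})^{-1/\alpha}$. Define
\[
h^y(v)=\E_b\sum_sK_sc_sz_s,\qquad\bar h=\E h^y .
\]
Since $G^y=\min_sc_sz_s$, we have $h^y\ge G^y$. Since $c_sz_s\ge\ell_s^y$ and $\pi'_s\ge\pi_s-2\sigma$,
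\begin{equation}\label{eq:h}
T(3m-\pay)+\ip y{TK}\le Th^y+O(\sigma).
\end{equation}

\emph{The cost of the noise.} Fix $v$ and $b$. Let $s^*$ minimize $c_s$, and put $c_*=c_{s^*}$, so that $\bar G\le c_*\le f$. Call $s$ \emph{likely} if $c_se^{-b(s)}$ is within a factor $e^{\kappa/20}$ of its minimum. If it exceeds the minimum by a factor $e^x$, then $K_s\le e^{-x/\alpha}$ and $c_s\le c_*e^{x+D(s,s^*)/8}$. As $1/\alpha=100m\Lambda/\kappa$, it follows that
\begin{equation}\label{eq:tail}
\sum_{s\text{ unlikely}}K_sc_s\le2c_*|\cS|\,e^{-(\kappa/20)(1/\alpha-1)}\le\frac\kappa{20}c_* .
\end{equation}
For likely $s$ we have $c_s-c_*\le c_*\bigl(\kappa/10+D(s,s^*)/4\bigr)$. Also, because $\E\min(z_{s^*},z_s)=1-D(s,s^*)/2$,
\[
\bar G\le\E\min(c_*z_{s^*},c_sz_s)\le c_*\E\min(z_{s^*},z_s)+(c_s-c_*)=c_s-c_*D(s,s^*)/2 .
\]
Eliminating $D(s,s^*)$ between these two inequalities gives $c_s\le2c_*-\bar G+\kappa c_*/5$. Together with \eqref{eq:tail}, this yields
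\begin{equation}\label{eq:cost}
\bar h-\bar G\le2(f-\bar G)+\kappa f/4 .
\end{equation}

\emph{The benefit of the noise.} Write $A_s=c_sz_s$, and define
\[
Z^y=\frac1\tau\,\E_b\sum_{s,s'}K_sK_{s'}\bigl(|A_s-A_{s'}|+2\alpha(A_s+A_{s'})\bigr).
\]
Each $\log K_s$ is $(2/\tau)$-Lipschitz. So is the logarithm of the expression in parentheses, because $|\partial_jA_s|\le2A_s/t$. Hence $Z^y$ is regular. Differentiating the logit formula gives
\[
\sum_s(\partial_jK_s)A_s=\frac1{2\tau}\sum_{s,s'}K_sK_{s'}\bigl(\partial_jw(v,s)-\partial_jw(v,s')\bigr)(A_s-A_{s'}).
\]
The derivatives of the $A_s$ and of $G^y$ contribute at most $4h^y/t$ to $|\partial_j(h^y-G^y)|$, and this is exactly the second part of $Z^y$. Thus $|\partial_j(h^y-G^y)|\le Z^y$.

If $s$ and $s'$ are both likely, then $c_s,c_{s'}=O(c_*)$ and $|\log(c_s/c_{s'})|\le\kappa/20+D(s,s')/8$. Averaging over $y$,
\[
\E|A_s-A_{s'}|\le|c_s-c_{s'}|+c_sD(s,s')=O(c_*)\bigl(\kappa+D(s,s')\bigr).
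\]
By \eqref{eq:tail}, all other pairs contribute $O(\kappa c_*)$ in total. Lemma~\ref{lem:noise} now gives
\[
\E Z^y\le\frac{O(c_*)}{\tau}\bigl(\kappa+\alpha m\Lambda^3\bigr)=O(m\Lambda^3/t)\,f .
\]
By the choice of $\omega$, we get $32m^2\omega^2\,\E Z^y\le\kappa f/4$.

\emph{Conclusion.} For each $(T,y)$, apply Lemma~\ref{lem:chain} to $G^y$ with $T'=P$ and $\mu=Q$. Apply Lemma~\ref{lem:compare} to $h^y-G^y$ with $T'=P$ and $\theta=1$. Neither resulting upper bound involves $T$, so the correlation between $T$ and $y$ does not matter when we take expectations:
\begin{align*}
\E\,Th^y&\le P\bar G+\Delta+2P(\bar h-\bar G)+\tfrac\kappa2Rf+O(\sigma\Lambda)\\
&\le Pf+3P(f-\bar G)+\Delta+\kappa Rf+O(\sigma\Lambda)&&\text{(by \eqref{eq:cost} and $P\le R$)}\\
&\le Qf+4\Delta+O(\sigma\Lambda)&&\text{(by \eqref{eq:budget}).}
\end{align*}
Since $Qf+4\Delta=5Qf-4\E W_y$, inequality \eqref{eq:goal} follows from \eqref{eq:budget} and \eqref{eq:h}.
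\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:plan}]
Start from the pair $(B_1,a_1)$ of Lemma~\ref{lem:start}. In round $r$, use the menu that Lemma~\ref{lem:round} gives for $(B_r,a_r)$, and let $(B_{r+1},a_{r+1})$ be the feasible pair that it gives for $T=T_r$. With $\lambda_r^0=\frac15(\frac45)^{r-1}$, the updates telescope:
\begin{align*}
(\tfrac45)^JB_{J+1}&=B_1-\sum_r\lambda_r^0T_rK_r,\\
(\tfrac45)^Ja_{J+1}&\le a_1-\sum_r\lambda_r^0T_r(3m-\pay_r)+C\sigma\Lambda .
\end{align*}
Feasibility at $y=0$ gives $a_{J+1}\ge0$. As $(\frac45)^J\le e^{-\Lambda}$, the second line yields $\sum_r\lambda_r^0T_r\pay_r\ge\ip pB-O(\sigma\Lambda)$.

Since $\pay_r\le m$, the second line also gives $(\frac45)^Ja_{J+1}=O(m)$. Apply feasibility to the cost vector that equals $Y_s$ at $s$ and $0$ elsewhere. This gives $(\frac45)^JB_{J+1}(s)\ge-O(m)/Y_s=-O(\gamma)B(s)$. Hence $\sum_r\lambda_r^0T_rK_r\le(1+C'\gamma)B$ for an absolute constant $C'$. Take $\lambda_r=\lambda_r^0/(1+C'\gamma)$, which loses a further $O(\gamma m)=O(\sigma)$ in revenue.
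\end{proof}

\section{Tight Bounds}\label{sec:tight}

\subsection{One Bidder}

We now prove Theorem~\ref{thm:single}. In this subsection, let $\Lambda=C_0\log\bigl(2m(1+1/\eps)\bigr)$, $\sigma=\eps/\Lambda^3$, and $\omega=\sigma/(m\Lambda^2)$. Two facts give the sharp dependence on $m$. The first is a finer comparison inequality. The second is that prices much above the optimal revenue are not needed.

\begin{lemma}\label{lem:sharp}
Let $P,T$ be product distributions with $d(P,T)\le\omega$. Let $F>0$ be $a$-Lipschitz, let $\log F$ be $b$-Lipschitz, and suppose that $\max F\le e^\Lambda\min F$. Then for all $\theta\in(0,1]$,
\[
TF\le\exp\Bigl(\theta(\Lambda+1)+\frac{24\omega^2bm^{3/2}}{\theta}\Bigr)\Bigl(PF+\frac{12\omega^2am}{\theta}\Bigr).
\]
\end{lemma}

\begin{lemma}\label{lem:cap}
Let $A=1+\sqrt{8m\Lambda}$. Every product distribution $P$ has a finite IR menu of priced lotteries, with prices in $[-m,\OPT(P)+A]$, whose revenue is at least $\OPT(P)-\sigma$.
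\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
We show that every product distribution $P$ has a menu that earns at least $\OPT(P)-O(\sigma\Lambda^2)$ under every product distribution $T$ with $d(P,T)\le\omega$. This suffices. By Theorem~\ref{thm:vc}, with the stated number of samples the empirical product $\hat P$ is within $\omega$ of $V$ with probability at least $1-\delta$. The claim for $P=V$ then gives $\OPT(\hat P)\ge\OPT(V)-O(\sigma\Lambda^2)$. The algorithm outputs the menu for $P=\hat P$, and loses $O(\sigma\Lambda^2)\le\eps$ in total.

Take the menu of Lemma~\ref{lem:cap}, with prices $\pi_s$ and regrets $\rho(v,s)$. Put
\[
\ell_s=\OPT(P)+2A-\pi_s\in[A,m\Lambda],\qquad G_u(v)=\min_s\ell_se^{\rho(v,s)/u}.
\]
If each price is discounted by $u\log(m\Lambda/\ell_s)\in[0,u\Lambda]$, then the menu remains IR and the bidder's choice attains this minimum. So the revenue of the discounted menu under any $T$ is at least
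\begin{equation}\label{eq:singlerev}
\OPT(P)+2A-TG_u-u\Lambda .
\end{equation}
Taking $T=P$ shows that $PG_u\ge2A-u\Lambda$. Near-optimality of the original menu gives $PG_u\le2A+\sigma$.

Let $u_i=2^i\sigma$ for $0\le i\le k$, where $u_k\in(A/2,A]$, so that $k<\Lambda$. Put $\hat G_i=e^{-u_i/A}G_{u_i}$, $\hat G_{k+1}=0$, and $F_i=\hat G_i-\hat G_{i+1}$. The two bounds on $PG_u$ give $PF_i=O(u_i\Lambda)$. We also have $F_i\ge u_i\hat G_i/(2A)\ge\sigma/(2e)$ and $|\partial_jF_i|\le3\hat G_i/u_i$. So Lemma~\ref{lem:sharp} applies to $F_i$ with $a=3m\Lambda/u_i$ and $b=6A/u_i^2$. For $\theta=2^{-i}/\Lambda^2$, its exponent is at most $2^{-i}$ and its additive term is at most $\sigma$. Hence
\[
TF_i-PF_i\le2^{1-i}PF_i+3\sigma=O(\sigma\Lambda).
\]
Summing over $i$ gives $T\hat G_0\le2A+O(\sigma\Lambda^2)$. As $\sigma\le A$, also $TG_\sigma=e^{\sigma/A}T\hat G_0\le2A+O(\sigma\Lambda^2)$. The claim follows from \eqref{eq:singlerev} with $u=\sigma$.
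\end{proof}

\subsection{The Lower Bound}

We construct exponentially many markets, in each of which a low and a high price are tied. The high types of a market are antipodal to its low types. Small unknown biases in the coordinates then break each tie by an amount that grows with $m$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $k$ be the largest even number that is at most $m/2$. The first $2k$ parameters of each bidder are bits, and the others are irrelevant. The first $k$ bits are fair, and $\xi$ denotes their sum minus $k/2$. We write the next $k$ bits as $b\in\{\pm1\}^k$. They have means $\beta z_l$, where $z\in\{\pm1\}^k$ is uniformly random and independent across bidders, and $\beta\sqrt k$ is at most a small constant. Denote the bidder's distribution by $V_z$, and the uniform distribution on the bits by $V_0$.

Let $A=\lfloor\sqrt k/20\rfloor$ and $q_j=\Pr[\xi\ge j]$. Since $\Pr[\xi=j]\le k^{-1/2}$, we have $q_j\in[0.4,0.5]$ for $1\le j\le2A$. Put $\psi_j=j$ for $0\le j\le A$, and $\psi_j=A+(2q_A/q_{2A}-1)(j-A)$ for $A<j\le2A$. The increments of $\psi$ lie in $[1,3/2]$.

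A type with $\xi\ge0$ has \emph{level} $\min(\xi,2A)$ and \emph{market} $b$. A type with $\xi<0$ has level $\min(-\xi,A)$ and market $-b$. Each bidder receives either nothing or one good $g\in\{\pm1\}^k$, with no constraints across bidders. A type of level $j$ and market $o$ values $g$ at $(\psi_j-\dist(o,g))^+$, where $\dist$ is Hamming distance. Flipping a bit changes this by at most $3/2$. The multilinear extension, scaled by $2/3$, is therefore a legal valuation. We ignore this constant scaling.

Under $V_0$, the market is uniform and independent of the level. Let $r_j=\psi_j\Pr[\text{level}\ge j]$. For $1\le j<2A$ we have $\psi_{j+1}q_{j+1}-\psi_jq_j\ge0.4-\psi_j/\sqrt k>0$. So $r_j$ increases on $j\le A$ and on $j>A$, and its maximum is $r^*=r_A=r_{2A}=2Aq_A$.

\emph{A seller who knows $z$.} Let $\mu(g)=\frac12-\frac14\sin(\ip zg/\sqrt k)$. For each $g$, offer $g$ with probability $\mu(g)$ at price $\mu(g)A$, and offer $g$ for sure at price $\mu(g)A+(1-\mu(g))\psi_{2A}$. A type that values $g$ at $x$ can get utility $\mu(g)(x-A)^+$ from these offers or from buying nothing. Since $\mu\ge1/4$ and $|\mu(g)-\mu(o)|(\psi_{2A}-A)\le\dist(g,o)/4$, no type gains by leaving her own market. We break ties toward higher prices and use $\mu(-b)=1-\mu(b)$. The revenue is then
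\[
Aq_A\,\E[3-2\mu(b)]=r^*+\tfrac12Aq_A\,\E\sin\bigl(\ip zb/\sqrt k\bigr).
\]
The last expectation is the imaginary part of $(\cos k^{-1/2}+\mathrm i\beta\sin k^{-1/2})^k$. This number has modulus at least $1/2$ and argument in $[\beta\sqrt k/2,\,2\beta\sqrt k]$. So the expectation is at least $\beta\sqrt k/8$, and the revenue per bidder is at least $r^*+\Delta$, where $\Delta=A\beta\sqrt k/40$.

\emph{A seller with $N$ samples.} Fix a bidder. Let $x^\Sigma(v)$ be the probability that report $v$ receives a good of positive value to $v$, given the samples $\Sigma$ from her distribution. This averages over everything concerning the other bidders, and it does not otherwise depend on her $z$. Let $x_z=\E[x^\Sigma\mid z]$. For any function $x$ on types, let $\bar x(o,j)$ be its $V_0$-average over market $o$ and level $j$. For $v$ of market $o$ and level $j$, define
\[
Y_x(v)=\psi_jx(v)-\sum_{l<j}(\psi_{l+1}-\psi_l)\,\bar x(o,l).
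\]
This is linear in $x$, and $|Y_x|\le3A$ when $0\le x\le1$.

Fix $z$, and let $u$ be the interim utility. For types $v,v'$ in one market with levels $j,j'$, BIC implies $u(v)\ge u(v')+(\psi_j-\psi_{j'})x_z(v')$. Averaging shows that $\bar x_z(o,j)$ is nondecreasing in $j$. Summing over levels and using IR shows that type $v$ pays at most $Y_{x_z}(v)$. Summation by parts, with $\bar x_z(o,-1)=0$, gives
\[
V_0Y_{x_z}=\E_o\sum_j\bigl(\bar x_z(o,j)-\bar x_z(o,j-1)\bigr)r_j\le r^* .
\]
So the revenue from this bidder, averaged over $z$, is at most $r^*+\E|(V_z-V_0)Y_{x^\Sigma}|$.

The density of $V_z$ with respect to $V_0$ is $1+\beta\ip zb$ plus a remainder whose $L^2(V_0)$ norm is at most $k\beta^2$. The vector $\hat Y=V_0[b\,Y_{x^\Sigma}]$ has Euclidean norm at most $3A$, by Bessel's inequality. Given $\Sigma$, the $z_l$ are independent with means $e_l=\tanh(S_l\operatorname{artanh}\beta)$, where $S_l$ is the sum of the samples of $b_l$. If $N\beta^2\le1$, then $\E e_l^2\le4\beta^2\E S_l^2\le8N\beta^2$. Since $\E[|\ip z{\hat Y}|\mid\Sigma]\le3A(1+\|e\|_2)$, we obtain
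\[
\E|(V_z-V_0)Y_{x^\Sigma}|\le3A\beta\sqrt k\,\bigl(k^{-1/2}+\beta\sqrt{8N}+\beta\sqrt k\bigr).
\]
This is at most $\Delta/10$ if $m_0$ is large and $\beta\sqrt k$ and $\beta\sqrt N$ are below a small constant.

Choose $\beta=\Theta(\eps/(nm))$ so that $n\Delta=2\eps$. The assumed range of $\eps$ makes $\beta\sqrt k$ small. Unless $N=\Omega(1/\beta^2)$, the average loss is at least $0.9n\Delta>\eps$, which proves the first statement.

For the second statement, apply the same revenue bound directly to the IC auction that the algorithm outputs. By Markov's inequality, its revenue reaches $r^*+\Delta/2$ with probability at most $1/5$.
\end{proof}

\section{Extensions}\label{sec:ext}

\subsection{Public Samples}

\begin{proof}[Proof of Corollary~\ref{cor:public}]
Use the general case of Section~\ref{sec:proof}, with tables of $N'=\tilde O(nm^3\eta^{-2}\log(2/\delta))$ rows. Since $\eta\le\eta_0\le\sigma^2/m^2$ and $\sigma\le m$, we have $nm^3/\eta^2\ge nm^5/\sigma^2$. So with probability at least $1-\delta/2$, every $V_i$ and every $T_r$ is close. Assume this event, and fix the tables. Admit the bidder whenever a round is selected, and use $B-\sum_r\lambda_rT_rK_r$ as the unsold inventory. A truthful bidder's surrogate now has distribution
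\[
\tilde B=B+\sum_r\lambda_r(V_i-T_r)K_r .
\]

Fix a bidder, a type $v$, and a surrogate $s$. Let $\tilde w(v,s)$ be her expected value when the other surrogates follow their distributions $\tilde B$. Reveal the other bidders' tables one at a time, add the corresponding terms to their distributions, and stop after any table that is not close. The partial sums are probability distributions up to that point. Thus $\tilde w(v,s)-w(v,s)$ is the final value of a martingale. Its increments have the form $\lambda_r(V_i-T_r)h$, where $h$ takes values in $[0,m]$ and is determined by earlier tables.

An empirical product is the average, over permutations of the columns, of the ordinary empirical distribution of the rows. By Jensen's inequality and Hoeffding's lemma, each increment is therefore conditionally sub-Gaussian with variance proxy $\lambda_r^2m^2/N'$. The proxies sum to at most $nm^2/N'$. Take a union bound over bidders, surrogates, and an $(\eta/16)$-net of types, which makes $e^{\tilde O(m)}$ events. With probability at least $1-\delta/4$, we get $|\tilde w-w|\le\eta/4$ everywhere.

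Values and expected payments then each differ by at most $\eta/4$ from those computed using $w$, under which truthful reporting is optimal. So the auction is $\eta$-BIC. The same martingale bound gives $|\sum_r\lambda_r(V_i-T_r)\pay_r|\le\eta$ for all bidders, with probability at least $1-\delta/4$. By Lemmas~\ref{lem:base} and~\ref{lem:plan}, the revenue is at least $\OPT_{\eta_0}(V)-O(n\sigma\Lambda+n\eta)\ge\OPT_\eta(V)-\eps$.
\end{proof}

\subsection{Exact BIC Requires Private Samples}

\begin{proof}[Proof of Theorem~\ref{thm:impossible}]
Bidder~1 has values uniform on $[0,1]^2$. Bidder~2 values item $j$ at $0$ with probability $q_j$ and at $1$ otherwise, where $q_1=a$, $q_2=100a^2$, and $a\in[0.01,0.0101]$. Call the set $I$ of items that she values at $0$ the \emph{state}.

A seller who knows $a$ can offer each item to bidder~2 at price $1$. From what remains, she can offer bidder~1 each item with probability $0.01$, as one package at price $0.01\sqrt{2/3}$. Bidder~1 accepts with probability $2/3$, so $\OPT\ge2-q_1-q_2+0.00544$.

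Suppose that one auction is BIC and interim IR for four distinct values of $a$. Let $u_I(v)$ and $x_I(v)$ be the utility and allocation of bidder~1 in state $I$. For each of the four values, her interim utility is convex, with her interim allocation as a subgradient. So the envelope identity
\[
u(v')-u(v)=\int_0^1\ip{x(v+r(v'-v))}{v'-v}\,dr
\]
holds for the corresponding average of the pairs $(u_I,x_I)$. The vector of state probabilities is an invertible linear image of $(1,a,a^2,a^3)$, so the four vectors are linearly independent. The identity therefore holds in each state separately.

Since allocations are nonnegative, it follows that $\E[u_I(v)-u_I(0)]\ge\E[(1-v_j)x_{I,j}(v)]$ for either item $j$. Bidder~2 pays at most her value in expectation, and type $0$ of bidder~1 has nonnegative interim utility. Hence the revenue is at most the average over states of
\[
\E\Bigl[\ip v{x_I(v)}-\bigl(u_I(v)-u_I(0)\bigr)+\sum_{j\notin I}\bigl(1-x_{I,j}(v)\bigr)\Bigr].
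\]
This is at most $2$ for $I=\emptyset$, at most $1+\E(2v_j-1)^+=5/4$ for $I=\{j\}$, and at most $1$ for $I=\{1,2\}$. The revenue is thus at most
\[
2-q_1-q_2+(q_1+q_2)/4+q_1q_2\le2-q_1-q_2+0.00519<\OPT-10^{-4}.
\]

So each auction succeeds for at most three values of $a$. For any $a$, the distribution of $N$ samples has density at most $4^N$ with respect to that for $a=0.01$. The success probabilities of an algorithm, summed over any finite set of values of $a$, are therefore at most $3\cdot4^N$. They cannot all be at least $c$.
\end{proof}

\appendix

\section{Omitted Proofs}\label{app}

\subsection{Proofs Omitted from Section~\ref{sec:proof}}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Since $12m^2\omega^2\le\tau$, inequality \eqref{eq:oneD} with $\beta=1/m$ gives $T_jZ\le P_j^+Z$ for every regular function $Z$ of one variable. The same holds for $T'_j$. Integrating out coordinates preserves regularity. So in the integral of a regular function against a product measure, replacing any factor $T_j$ or $T'_j$ by $P_j^+$ can only increase the result. In particular, $TZ\le RZ$.

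For the second claim, replace $T_j$ by $T'_j$ one coordinate at a time. Use \eqref{eq:oneD} with $d(T,T')\le2\omega$ and $\beta=\theta/(2m)$. This gives
\[
TF\le(1+\beta)^m\Bigl(T'F+\frac{8\omega^2}{\beta}\sum_j\bigl(T'_{<j}\otimes U_j\otimes T_{>j}\bigr)Z\Bigr).
\]
The sum is at most $m\,RZ$, and $(1+\beta)^m\le1+\theta\le2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
Consider all choices of close distributions $\hat V_i$, together with an interim IR and $\eta_0$-BIC auction for their product. Pick one whose revenue is within $\sigma$ of the supremum. If all $V_i$ are close, this revenue is at least $\OPT_{\eta_0}(V)-\sigma$. Each bidder's interim payments are at most $m$ and differ from one another by at most $2m$. If their supremum is negative, add a constant to make it $0$. Thus we may assume that they lie in $[-2m,m]$.

In the general case we next change the priors, one bidder at a time, to $\hat V_i^\circ=(\hat V_i+2\kappa R_i)/\zeta_i$. When bidder $i$ reports $v$, \emph{flag} her with probability equal to the density of $2\kappa R_i/\zeta_i$ with respect to $\hat V_i^\circ$ at $v$. If she is flagged, replace the other reports by fresh draws from their current priors, and charge the other bidders nothing. Her own interim outcomes and payments do not change. With probability $1/\zeta_i$, any other bidder faces the previous auction with the previous priors. Otherwise she receives, for free, an outcome that is independent of her report. So interim IR, $\eta_0$-BIC, and the range of the interim payments are preserved. Each step loses $O(nm\kappa)$ in revenue, for a total of $O(n^2m\kappa)=O(n\sigma)$. In the downward-closed case we skip this step and put $\hat V_i^\circ=\hat V_i$.

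Given a surrogate profile, replace each cell $s$ by a draw from $\hat V_i^\circ$ conditioned on $s$, and each $\bot$ by a draw from $\hat V_i$. Run the auction on these reports. Then use downward closure to give value $0$ to each bidder whose surrogate is $\bot$. In both cases, a surrogate drawn from $B_i$ produces a report with distribution $\hat V_i^\circ$.

Let $p(s)$ be the average interim payment over the cell $s$. Property~3 holds by definition. Property~1 holds because the mass placed on $\bot$ costs $O(\kappa m)=O(\sigma)$ per bidder. Property~2 follows from IR and $\eta_0$-BIC, since the values of two types in one cell differ by at most $\eta_0$ on every outcome.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
Put $\Delta=\mu\ell_o-W_y(\mu)\ge0$, $k=\lceil\Lambda\rceil$, and $t_i=2^it$. Write $G_t=\sum_{i=0}^kF_i$, where $F_i=G_{t_i}-G_{t_{i+1}}$ for $i<k$ and $F_k=G_{t_k}$. Each $F_i$ is nonnegative and satisfies $|\partial_jF_i|\le3G_t/t_i$, and this upper bound is a regular function. Lemma~\ref{lem:compare} with $\theta=2^{-i-1}$ gives
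\[
TF_i-T'F_i\le2^{-i-1}T'F_i+\frac{192m^2\omega^2}{t}RG_t .
\]
For $i<k$, inequality \eqref{eq:WG} gives $T'F_i\le\mu F_i\le\mu\ell_o-\mu G_{t_{i+1}}\le\Delta+4t_i\Gamma$. For $i=k$, we have $T'F_k\le T'G_t\le RG_t$. Summing, and using $t\Gamma=\sigma$,
\[
TG_t-T'G_t\le\Delta+2k\sigma+\Bigl(2^{-k-1}+\frac{192(k+1)m^2\omega^2}{t}\Bigr)RG_t .
\]
The coefficient of $RG_t$ is at most $\kappa/4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:start}]
Fix $y$, and let $\mu=\hat V+2\kappa R$. Price each cell $s$ at $p(s)-\eta_0$, and price $\bot$, if present, at $0$. These prices are standard. Let $\ell^0$ be their losses. By Lemma~\ref{lem:base}, a type in a cell $s\in\cS$ has regret at most $3\eta_0=3\gamma t$ for $s$. So $G_t\le e^{3\gamma}\ell^0_s$ on $s$. In the general case this gives
\begin{equation}\label{eq:start}
\mu G_t\le e^{3\gamma}\zeta\ip{\ell^0}{B}.
\end{equation}

In the downward-closed case, raise to $2m$ the price of every cell with $\ell_s^0>\ell_\bot^0$. Such cells are then never chosen, so the smoothed loss of the new prices satisfies $G_t\le\ell_\bot^0$ everywhere. The bound $G_t\le e^{3\gamma}\ell_s^0$ on $s$ persists. For an unchanged cell it follows from the regret bound, and for a changed cell it follows from $\ell_\bot^0<\ell_s^0$. Hence \eqref{eq:start} holds in this case too.

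By \eqref{eq:WG} and $e^{3\gamma}\zeta=1+O(\gamma)$, we conclude that
\[
W_y(\mu)\le\ip y{B_1}+3m-\ip pB+O(\sigma).
\]
Now take standard prices and a best response $o$ that attain $W_y(\mu)$ up to $\sigma$. For these prices, \eqref{eq:WG} and Lemma~\ref{lem:chain} with $T=P$ and $T'=\hat V$ give
\[
W_y\le PG_t+\kappa RG_t+2\sigma\le\hat VG_t+2\kappa RG_t+O(\sigma\Lambda)\le\mu\ell_o+O(\sigma\Lambda)\le W_y(\mu)+O(\sigma\Lambda).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:noise}]
Let $k=\lceil\log_2(1/\alpha)\rceil$. For $1\le l\le k$ and $c\in\cS$, draw independent exponential random variables $E_{l,c}$ of mean $1$. Define
\[
b(s)=\frac1{8k}\sum_{l=1}^k\max_{c\in\cS}\bigl(2^{-l}E_{l,c}-D(s,c)\bigr).
\]
This function is $\frac18$-Lipschitz. Call the maximizer in the $l$th term, which is almost surely unique, the \emph{$l$-center} of $s$.

Fix $l$ and $c$, and fix all the variables except $E=E_{l,c}$. Let $\phi(E)$ be the probability that the draw $s$ has $l$-center $c$. As $E$ grows, points can acquire this center but cannot lose it. Between these moments, the weights of points with center $c$ grow exponentially at rate $r=2^{-l}/(8k\alpha)$, and all other weights stay fixed. So $\phi$ is nondecreasing, and $\phi'=r\phi(1-\phi)$ between its jumps. Integrating by parts,
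\[
r\int_0^\infty\phi(1-\phi)e^{-E}\,dE\le\int_0^\infty e^{-E}\,d\phi\le\int_0^\infty\phi\,e^{-E}\,dE .
\]
Average over the other variables and sum over $c$. This shows that $s$ and $s'$ have different $l$-centers with probability at most $1/r=8k\alpha2^l$.

Let $M=\log(k|\cS|/\alpha)\ge1$. With probability at least $1-\alpha$, all $E_{l,c}$ are at most $M$. In that event every point is within distance $2^{-l}M$ of its $l$-center. If $l$ is the first index at which the centers of $s$ and $s'$ differ, then $D(s,s')\le4M2^{-l}$; for $l=1$ this uses the bound on the diameter. If there is no such index, then $D(s,s')\le2M\alpha$. Therefore
\[
\E D(s,s')\le2\alpha+2M\alpha+\sum_{l=1}^k4M2^{-l}\cdot8k\alpha2^l=O(\alpha k^2M).\qedhere
\]
\end{proof}

\subsection{Proofs Omitted from Section~\ref{sec:tight}}

\begin{proof}[Proof of Lemma~\ref{lem:sharp}]
We first show that for a function $F$ of the single coordinate $j$,
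\begin{equation}\label{eq:hyper}
T_jF\le\Bigl(1+\frac\theta m+\frac{24\omega^2b\sqrt m}{\theta}\Bigr)\|F\|_{L^{1+\theta}(P_j)}+\frac{12\omega^2a}{\theta}.
\end{equation}
By scaling $F$ and $a$ together, assume that $P_jF=1$. Let $\chi(y)=\min\{1,\max\{|y-1|,m^{-1/2}\}\}$. Write
\[
T_jF-1=\int_1^\infty(T_j-P_j)\{F>y\}\,dy-\int_0^1(T_j-P_j)\{F<y\}\,dy,
\]
and apply \eqref{eq:level} at level $y$ with $\beta=\theta\chi(y)/6$. This gives
\[
T_jF\le1+\frac\theta6P_j\bigl[|F-1|\chi(F)\bigr]+\frac{12\omega^2}{\theta}\int\frac{|F'|}{\chi(F)}\,dU .
\]
The last integrand is at most $2b\sqrt m$ where $F\le2$, and at most $a$ elsewhere. For all $y>0$,
\[
|y-1|\chi(y)\le\min\{|y-1|,(y-1)^2\}+1/m\le3(y\log y-y+1)+1/m .
\]
Finally, Jensen's inequality for the probability measure $F\,dP_j$ gives
\[
\|F\|_{1+\theta}\ge\exp\Bigl(\frac{\theta}{1+\theta}P_j[F\log F]\Bigr)\ge1+\frac\theta2P_j[F\log F]\ge1 .
\]
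Combining these bounds proves \eqref{eq:hyper}.

Taking an $L^{1+\theta}$ norm over some coordinates preserves both Lipschitz assumptions in the remaining ones. We may therefore apply \eqref{eq:hyper} to the $m$ coordinates in turn, which gives
\[
TF\le\exp\Bigl(\theta+\frac{24\omega^2bm^{3/2}}{\theta}\Bigr)\Bigl(\|F\|_{L^{1+\theta}(P)}+\frac{12\omega^2am}{\theta}\Bigr).
\]
It remains to note that $\|F\|_{L^{1+\theta}(P)}\le e^{\theta\Lambda}PF$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cap}]
Take a nearly optimal IC and IR auction. Its prices are at most $m$ and differ by at most $m$, so after a shift we may assume that they lie in $[-m,m]$. Each option is a pair consisting of a bounded $1$-Lipschitz value function and a price. By the Arzel\`a--Ascoli theorem, the options have a finite $\alpha$-net in the supremum norm, for any $\alpha>0$. Each type has an option in the net whose regret is at most $2\alpha$ and whose price is within $\alpha$ of her old one. Following Nisan, offer the net with each price $\pi$ discounted by $\sqrt\alpha(\pi+m)+2\alpha$. This menu is IR, and each type's payment drops by $O(m\sqrt\alpha)$. So some finite menu earns at least $\OPT(P)-\sigma/2$. After deleting unchosen options and shifting again if necessary, its prices lie in $[-m,m]$.

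Let $\bar\pi=\OPT(P)+A$ and $r=\sqrt{8m\Lambda}=A-1$. Let $E$ be the set of types that pay at least $\bar\pi$. We claim that $P(E)<e^{-\Lambda}$. Otherwise, apply McDiarmid's inequality to the $\ell_1$ distance from $E$. It shows that all types but a set of mass $e^{-\Lambda}$ are at distance less than $r/2$ from $E$. Lower every price that is at least $\bar\pi$ by $r$. Each of these types now chooses a discounted option and pays at least $\OPT(P)+1$. The revenue is then at least $\OPT(P)+1-(2m+1)e^{-\Lambda}>\OPT(P)$, a contradiction.

Now lower every price above $\bar\pi$ in the finite menu to $\bar\pi$. Types outside $E$ keep their choice or pay more, and types in $E$ pay $\bar\pi$. The loss is at most $me^{-\Lambda}\le\sigma/2$.
\end{proof}

\end{document}
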